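# Sharp conditions for large deviations on towers and for smooth interval maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chung proved large deviation estimates for Markov towers under a sufficient "nonsteep" condition and applied them to smooth interval maps. We replace his condition by one that is necessary and sufficient. We also prove the level-2 large deviation principle for every topologically transitive $C^\infty$ interval map, with no assumption on the critical set. For $C^r$ maps the upper bound holds up to an explicit error of order $1/r$, which is optimal for every integer $r\ge3$. For every finite $r$, the principle fails for some topologically exact $C^r$ unimodal map with negative Schwarzian derivative.

## 1. Introduction

Let $\xi_n$ be measurable maps from a finite measure space, with measure $m$, to a compact metrizable space $K$. For an upper semicontinuous $q:K\to[-\infty,0]$ and $\kappa\ge0$, consider the bounds

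$$\liminf_n \tfrac1n\log m(\xi_n\in G)\ge\sup_G q\qquad(G\text{ open}),\tag{L}$$

$$\limsup_n \tfrac1n\log m(\xi_n\in C)\le\sup_C q+\kappa\qquad(C\text{ closed}).\tag{U$_\kappa$}$$

The *large deviation principle* (LDP) with rate function $q$ means (L) and (U$_0$). We write $\operatorname{reg}F$ for the least upper semicontinuous majorant of $F$, $S_n\psi$ for Birkhoff sums, $h(\mu)$ for entropy, and $\mu(\psi)=\int\psi\,d\mu$. For an interval map, the *level-2* LDP concerns Lebesgue measure $m$ and the empirical measures $\xi_n(x)=\delta_x^n=\frac1n\sum_{j<n}\delta_{f^jx}$.

### 1.1. Previous results

Chung [C, Theorem 1] proved large deviation bounds for half-lines on nonsteep towers. He gave an example showing that some condition is needed. He also observed that nonsteepness is not necessary, since superexponential tails suffice as well. As an application he obtained the level-2 LDP for topologically exact $C^2$ interval maps with a nonsteep inducing scheme.

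After work on Benedicks–Carleson maps [CT1], the best results known to us for smooth interval maps are the following.

- Chung, Rivera-Letelier and Takahasi [CRT] proved the LDP for topologically exact maps with Hölder derivative and only non-flat critical points.
- Chung and Takahasi [CT2] allowed one flat critical point. Their maps are exact and unimodal with negative Schwarzian derivative, and the critical point is non-recurrent with a prescribed order of flatness.
- Takahasi and Tsujii [TT] treated all S-unimodal maps with a non-flat critical point, and gave a non-transitive bimodal counterexample. They suggested that the LDP might fail for an S-unimodal map with a non-recurrent flat critical point.

### 1.2. The exact condition on towers

We use the setting of [C], except that the partitions may be countably infinite.

Let $(X,m)$ be a standard Borel probability space and let $X=X_0\supset X_1\supset\cdots$. Let $\mathcal P_k$ be a countable partition of $X_k$ into sets of positive measure, each contained in $X_{k+1}$ or disjoint from it. Each member of $\mathcal P_{k+1}$ lies in a member of $\mathcal P_k$. Define the return time $R$ by $X_k=\{R>k\}$.

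The tower is $\bigsqcup_kX_k\times\{k\}$, with the measure $m$ on each level. We identify $X$ with level $0$. The *cells* are the sets $J\times\{k\}$ with $J\in\mathcal P_k$.

A set $J\in\mathcal P_k$ disjoint from $X_{k+1}$ is a *return set*, and comes with a bi-nonsingular bijection $g_J:J\to X$. The tower map is $T(x,k)=(g_Jx,0)$ on these cells and $T(x,k)=(x,k+1)$ elsewhere. An *$n$-cylinder* is a nonempty set obtained by prescribing the cells visited at times $0,\dots,n-1$. As in [C], we assume:

- **Admissibility.** Each infinite sequence of return sets is the return itinerary of exactly one point of $X$.
- **Bounded distortion.** For a positive version of the Jacobian and some $D\ge1$, the function $\operatorname{Jac}T^n$ varies by a factor at most $D$ on every $n$-cylinder.

The standard Borel assumption only makes the symbolic coding measurable. On the abstract measure spaces of [C], one can instead take invariant measures on the σ-algebra generated by cylinders.

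Let $\operatorname{var}_n\psi$ be the supremum of the oscillations of $\psi$ on $n$-cylinders. Let $\mathcal F$ be the class of bounded real functions with $\operatorname{var}_n\psi\to0$. Let $\mathcal M_0$ be the set of invariant probabilities carried by finitely many cells. For $\nu\in\mathcal M_0$ and $\psi\in\mathcal F^d$, put

$$F(\nu)=h(\nu)-\nu(\log\operatorname{Jac}T),\qquad F_\psi(t)=\sup\{F(\nu):\nu\in\mathcal M_0,\ \nu(\psi)=t\}.$$

Then $q_\psi=\operatorname{reg}F_\psi$ is Chung's rate function.

Call $J\in\mathcal P_k$ *$\varepsilon$-steep* if

$$m\big(J\cap\{R\le(1+\varepsilon)k\}\big)<e^{-\varepsilon k}m(J),$$

and let $Y_k(\varepsilon)$ be the union of the $\varepsilon$-steep members of $\mathcal P_k$.

**Theorem 1.** *The following are equivalent.*

(a) *For every $\varepsilon>0$, $\ \lim_k\frac1k\log m(Y_k(\varepsilon))=-\infty$.*

(b) *For every $d$ and every $\psi\in\mathcal F^d$, the averages $S_n\psi/n$ on $(X,m)$ satisfy the LDP with rate function $q_\psi$.*

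(c) *For every $\psi\in\mathcal F$, some rate function satisfies (L) for all half-lines $(a,\infty)$ and (U$_0$) for all half-lines $[a,\infty)$.*

(d) *The limit of $\frac1n\log\int_Xe^{S_n\psi}dm$ exists for every $\psi$ that is constant on cells and takes at most three values.*

Chung's nonsteep condition asks that $m(J\cap\{R\le k+l_k\})\ge\gamma_km(J)$ for all $J\in\mathcal P_k$, where $l_k=o(k)$ and $\log\gamma_k=o(k)$. It makes $Y_k(\varepsilon)$ empty for large $k$, so Theorem 1 contains [C, Theorem 1]. Superexponential tails also imply (a).

Condition (a) is strictly weaker than these two alternatives. To see this, place a tower with geometric tail and a steep tower with superexponential tail over the two halves of $X$.

### 1.3. Interval maps

Let $f$ be a $C^1$ self-map of a compact interval $I$. Put

$$F(\mu)=h(\mu)-\int\log|f'|\,d\mu$$

for invariant probabilities $\mu$, and $F(\mu)=-\infty$ otherwise. Let $\Lambda(f)=\lim_n\frac1n\log\sup|(f^n)'|$.

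Let $\theta(f)$ be the infimum of those $\theta\in[0,1]$ for which there is a constant $C$ such that

$$\sup_J|f'|\le C\left(\frac{|fJ|}{|J|}\right)^{1-\theta}\quad\text{for all nondegenerate compact intervals }J\subset I.\tag{1}$$

The value $\theta=1$ is always allowed.

**Theorem 2.** *Let $f$ be a topologically transitive $C^1$ interval map and let $q=\operatorname{reg}F$. The empirical measures satisfy (L) and (U$_\kappa$) with $\kappa=\theta(f)\Lambda(f)$.*

*If $f$ is $C^r$ with $r>1$, then $\theta(f)\le1/r$. Moreover $\theta(f)=0$ if each critical point $c$ satisfies one of the following:*

(i) *$f$ is $C^\infty$ near $c$;*

(ii) *$|f'(x)|\asymp|x-c|^\alpha$ near $c$, for some $\alpha>0$;*

(iii) *for each $\theta\in(0,1)$ there is $C$ with $C^{-1}|f-f(c)|\le|f'|\le C|f-f(c)|^{1-\theta}$ near $c$.*

*In particular, **every transitive $C^\infty$ interval map satisfies the level-2 LDP**. When $\theta(f)=0$, the function $q$ is unchanged if, as in [C], one sets $F=-\infty$ on measures whose Lyapunov exponent is not almost everywhere positive.*

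In the $C^\infty$ case the critical points may be flat, recurrent and infinite in number. Case (ii) contains the main theorem of [CRT] and removes its Hölder assumption.

Case (iii) covers the maps of [CT2]. In suitable $C^1$ coordinates at the critical value, those maps have the form $G=|\xi(x)|^{\ell(x)}$, where $\xi$ is a diffeomorphism with $\xi(c)=0$ and $\ell(x)\to\infty$ as $x\to c$. Their choices of $\ell$ give $1\le|(\log G)'|\le C|\log G|/|x-c|=G^{-o(1)}$.

Transitivity cannot be dropped, by [TT]. The next theorem shows that $C^\infty$ cannot be replaced by any finite smoothness.

**Theorem 3.** *For every real $\rho\ge3$ there is a topologically exact unimodal map $f$, with $\Lambda(f)=\log2$ and a fixed point $p$, such that:*

- *$f$ is $C^r$ for every integer $r<\rho$;*
- *away from its unique critical point $c$, the map is $C^\infty$ with negative Schwarzian derivative;*
- *$c$ is non-recurrent, and $f(x)-f(c)=O(|x-c|^N)$ for every $N$;*
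- *with $G$ ranging over the neighbourhoods of $\delta_p$,*

$$\inf_G\limsup_n\tfrac1n\log m(\delta_x^n\in G)=0,\qquad\inf_G\liminf_n\tfrac1n\log m(\delta_x^n\in G)\le-\frac{\log2}{\rho}.\tag{2}$$

Under an LDP, both quantities in (2) would equal the value of the rate function at $\delta_p$. So this map satisfies no LDP, which confirms the suggestion in [TT].

By (2), the bounds (L) and (U$_\kappa$) together force $\kappa\ge\Lambda(f)/\rho$. Letting $\rho\downarrow r$ shows that the coefficient $1/r$ in Theorem 2 is optimal for every integer $r\ge3$.

**Sources of the methods.** Proving upper bounds with finite horseshoes is the strategy of [C, CRT]. We use topological horseshoes whose branches may contain critical points, so that only an upper bound on derivatives is needed (Lemma 9). For non-flat critical points, that bound is related to the subexponential ratio estimates of [CRT]. Errors of the form $\Lambda(f)/r$ are familiar from Yomdin's theory [Y, B, D], although we need only a Landau–Kolmogorov inequality. Both counterexample constructions develop the lacunary example of [C, §3].

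## 2. Three general lemmas

These are versions of standard arguments; compare [DZ, §4.5], [K] and [C].

**Lemma 4.** *Let $K$ be a compact convex metrizable subset of a Hausdorff locally convex space, and let $F:K\to[-\infty,0]$ be concave. Suppose that, for every continuous linear functional $\ell$,*

$$\limsup_n\tfrac1n\log\int e^{n\ell(\xi_n)}dm\le\sup_K(F+\ell)+\kappa.$$

*Then (U$_\kappa$) holds with $q=\operatorname{reg}F$.*

*Proof.* The function $q$ is concave and upper semicontinuous. If $a>q(x)$, the Fenchel–Moreau theorem gives $\ell$ with $\sup(F+\ell)-\ell(x)<a$. By Chebyshev's inequality, $x$ has a neighbourhood $G$ with $\limsup\frac1n\log m(\xi_n\in G)\le a+\kappa$. Given a closed set $C$ and $a>\sup_Cq$, cover $C$ by finitely many such neighbourhoods. ∎

In the next two lemmas $T$ is any measurable map. Let $m$ be a nonzero finite measure on a subset $X$ of its phase space, and let $\psi$ be a bounded measurable $\mathbb R^d$-valued function.

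Call $(t,c)\in\mathbb R^d\times\mathbb R$ *realizable* if, for every $\varepsilon>0$, there are $n\ge1$ and a measurable $G\subset X\cap T^{-n}X$ such that $|S_n\psi-nt|\le\varepsilon n$ on $G$ and

$$m(G\cap T^{-n}E)\ge e^{n(c-\varepsilon)}m(E)\quad\text{for all measurable }E\subset X.\tag{3}$$

**Lemma 5.** *If $(t,c)$ is in the closed convex hull of the realizable pairs, then for every $\eta>0$,*

$$\liminf_n\tfrac1n\log m\big(|S_n\psi/n-t|<\eta\big)\ge c.$$

*Proof.* It suffices to treat a finite convex combination $(t,c)=\sum\alpha_i(t_i,c_i)$. Take $\varepsilon<\eta$ and corresponding $(n_i,G_i)$. Consider the points that follow $\lfloor\alpha_1n/n_1\rfloor$ consecutive blocks of length $n_1$ starting in $G_1$, then $\lfloor\alpha_2n/n_2\rfloor$ blocks of length $n_2$ starting in $G_2$, and so on.

The blocks occupy $n-O(1)$ iterates, so these points satisfy $|S_n\psi-nt|\le\varepsilon n+O(1)$. Repeated use of (3) shows that their measure is at least $e^{n(c-\varepsilon)-O(1)}$. Let $\varepsilon\to0$. ∎

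**Lemma 6.** *Let $\mathcal W$ be a finite family of disjoint measurable sets, with weights $w_W>0$ of sum $Z$. Let $\nu$ be a $T^n$-invariant probability under which the successive members of $\mathcal W$ visited by $T^n$ are independent with law $(w_W/Z)$. Put $\mu=\frac1n\sum_{j<n}T^j_*\nu$. If $u\in L^1(\mu)$ and $S_nu\ge\log w_W$ on each $W$, then*

$$n\big(h(\mu)+\mu(u)\big)\ge\log Z.$$

*Proof.* With $p_W=w_W/Z$, we have $nh(\mu)=h_\nu(T^n)\ge-\sum p_W\log p_W$ and $n\mu(u)\ge\sum p_W\log w_W$. Add these inequalities. ∎

## 3. Proof of Theorem 1

If $A$ is a cylinder of length $n$ or $n+1$, then $T^n$ is injective on $A$. Bounded distortion gives

$$D^{-1}\frac{m(E)}{m(T^nA)}\le\frac{m(A\cap T^{-n}E)}{m(A)}\le D\frac{m(E)}{m(T^nA)}\qquad(E\subset T^nA).\tag{4}$$

The image of a cell is a union of cells. Hence $T^n$ maps each $(n+1)$-cylinder onto a cell.

An *$n$-loop* is an $n$-cylinder $W\subset X$ with $T^nW=X$. The $n$-loops partition $X\cap T^{-n}X$, and on each of them

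$$D^{-1}\le m(W)\operatorname{Jac}T^n\le D.\tag{5}$$

For $\psi\in\mathcal F$, the oscillation of $S_n\psi$ on an $n$-cylinder is at most $\omega_n:=\sum_{j=1}^n\operatorname{var}_j\psi=o(n)$.

### 3.1. The lower bound holds on every tower

Let $\psi\in\mathcal F^d$ and let $\nu\in\mathcal M_0$ be ergodic. Then $\nu(X)>0$, and $\log\operatorname{Jac}T$ is bounded on the cells carrying $\nu$. By admissibility these cells form a finite generator.

The ergodic theorem gives $\limsup_n\nu(X\cap T^{-n}X)\ge\nu(X)^2$. Combine this with the theorems of Birkhoff and Shannon–McMillan–Breiman, and with (5). For every $\varepsilon>0$ we obtain infinitely many $n$ for which at least $e^{n(h(\nu)-\varepsilon)}$ of the $n$-loops $W$ satisfy

$$m(W)\ge e^{-n(\nu(\log\operatorname{Jac}T)+\varepsilon)},\qquad\sup_W|S_n\psi-n\nu(\psi)|\le\varepsilon n.$$

Applying (4) to these loops shows that $(\nu(\psi),F(\nu))$ is realizable.

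For general $\nu\in\mathcal M_0$, the ergodic decomposition places $(\nu(\psi),F(\nu))$ in the closed convex hull of such pairs. Lemma 5 gives $F\le0$ and the bound (L) with $q_\psi$.

### 3.2. (a) implies (b)

Condition (a) forces the existence of a return set, so $\mathcal M_0\neq\emptyset$. For scalar $\psi\in\mathcal F$, the number

$$P=\sup_{\nu\in\mathcal M_0}\big(F(\nu)+\nu(\psi)\big)$$

is therefore finite. Since $F$ is affine, every $F_\psi$ is concave. By Lemma 4, it suffices to prove for scalar $\psi$ that

$$\limsup_n\tfrac1n\log\int_Xe^{S_n\psi}dm\le P.\tag{6}$$

Put $Z_n=\int_{X\cap T^{-n}X}e^{S_n\psi}dm$. By admissibility, each finite family of $n$-loops generates a full shift for $T^n$. Apply Lemma 6 with

$$u=\psi-\log\operatorname{Jac}T,\qquad w_W=D^{-1}m(W)e^{\inf_WS_n\psi}.$$

The resulting measures belong to $\mathcal M_0$. Taking the supremum over finite families gives

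$$Z_n\le De^{\omega_n+nP}.\tag{7}$$

Fix $\varepsilon\in(0,1)$. Split the integral in (6) according to the cell $J\times\{k\}$ containing $T^nx$.

*Case 1: $k\le\varepsilon n$.* Since $T^{n-k}x\in X$, the contribution is at most

$$e^{\varepsilon n\|\psi\|_\infty}\sum_{k\le\varepsilon n}Z_{n-k}.$$

*Case 2: $k>\varepsilon n$ and $J$ is $\varepsilon$-steep.* By (4), applied to the $(n-k)$-loops, the contribution is at most

$$De^{n\|\psi\|_\infty}\sum_{\varepsilon n<k\le n}m(Y_k(\varepsilon)).$$

This is superexponentially small by (a).

*Case 3: $k>\varepsilon n$ and $J$ is not $\varepsilon$-steep.* These points form a union of $(n+1)$-cylinders. By (4), a proportion at least $D^{-1}e^{-\varepsilon n}$ of each such cylinder returns to $X$ at a time in $(n,(1+\varepsilon)n]$. So the contribution is at most

$$De^{\varepsilon n+\omega_n+\varepsilon n\|\psi\|_\infty}\sum_{n<l\le(1+\varepsilon)n}Z_l.$$

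By (7), the left side of (6) is at most $P+\varepsilon(1+\|\psi\|_\infty+|P|)$. Let $\varepsilon\to0$.

### 3.3. (b) implies (c), and (c) implies (d)

The first implication is immediate. Assume (c), with rate function $q$.

The inequality $\int e^{S_n\psi}dm\ge e^{na}m(S_n\psi/n>a)$ shows that the lower limit in (d) is at least $\sup_t(t+q(t))$. Next, cover $[-\|\psi\|_\infty,\|\psi\|_\infty]$ by finitely many intervals $[a_i,a_i+\eta]$. The upper limit in (d) is at most

$$\max_i\Big(a_i+\eta+\sup_{t\ge a_i}q(t)\Big)\le\eta+\sup_t(t+q(t)).$$

Since $\eta>0$ is arbitrary, the limit exists.

### 3.4. (d) implies (a)

Suppose (a) fails. Then there are $\varepsilon>0$, $\beta\in[0,\infty)$ and $k_i\to\infty$ such that $Y^i=Y_{k_i}(\varepsilon)$ has measure $e^{-(\beta+o(1))k_i}$. Put $s_i=\lfloor\varepsilon k_i/2\rfloor$. Choose $M$ so large that

$$P:=\frac{M\varepsilon/2-\beta}{1+\varepsilon/2}\ge1+\log(4D),$$

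and set $P'=P-\varepsilon/(2+\varepsilon)$. Then $\log(4D)<P'<P<M$, and

$$e_i:=e^{-\varepsilon k_i}m(Y^i)\,e^{Ms_i-P'(k_i+s_i)}=e^{-(\varepsilon/2+o(1))k_i}.$$

Pass to a subsequence with $k_{i+1}>(1+\varepsilon)k_i$, $\ k_i/k_{i+1}\to0$ and $\sum_ie_i\le1/(4D)$. Define

$$\psi(x,j)=\begin{cases}M&x\in Y^i,\ k_i\le j<k_i+s_i,\\-M&x\in Y^i,\ k_i+s_i\le j<k_i+2s_i,\\0&\text{otherwise.}\end{cases}$$

This function is constant on cells. For $x\in X$ and $j\le R(x)$, the sum $S_j\psi(x)$ vanishes unless $x\in Y^i$ and $k_i<j<k_i+2s_i$ for some $i$. In that case

$$S_j\psi(x)=M\big(s_i-|j-k_i-s_i|\big).\tag{8}$$

*The upper limit is at least $P$.* By steepness, the set $Y^i\cap\{R>(1+\varepsilon)k_i\}$ has measure at least $(1-e^{-\varepsilon k_i})m(Y^i)$. On this set $S_{k_i+s_i}\psi=Ms_i$. Taking $n=k_i+s_i$ proves the assertion.

*The lower limit is at most $P'$.* Put

$$\Theta=\int_{\{R<\infty\}}e^{S_R\psi-P'R}dm.$$

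The points with $S_R\psi=0$ contribute at most $e^{-P'}\le1/(4D)$. Every other point lies in some set $Y^i\cap\{k_i<R<k_i+2s_i\}$, whose measure is at most $e^{-\varepsilon k_i}m(Y^i)$. On that set, (8) and $0<P'<M$ give

$$S_R\psi-P'R\le Ms_i-P'(k_i+s_i).$$

So that set contributes at most $e_i$. Hence $D\Theta\le1/2$.

By (4), the points whose first $l$ return sets are $J_1,\dots,J_l$ have measure at most $D^l\prod_a m(J_a)$. Both $R$ and $S_R\psi$ are constant on return sets.

Split an orbit segment of length $n=k_{i+1}$ into $l$ complete excursions from the base and one unfinished excursion. By (8), the unfinished excursion contributes at most $Ms_i$ to $S_n\psi$. Therefore

$$e^{-P'n}\int_Xe^{S_n\psi}dm\le e^{Ms_i}\sum_{l\ge0}(D\Theta)^l\le2e^{Ms_i}=e^{o(n)}.$$

Since $P'<P$, statement (d) fails. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

Normalize $I=[0,1]$. Write $L=\max(2,\sup|f'|)$ and $\Lambda=\Lambda(f)$. Since $f$ is onto, $\Lambda\ge0$. All entropies are at most $\log L$.

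We use two facts from [R, Theorem 2.19 and Proposition 2.34].

- A transitive interval map is either mixing, or exchanges two compact intervals that cover $I$ and on each of which $f^2$ is mixing.
- A mixing $C^1$ interval map is topologically exact: every nondegenerate interval has an iterate equal to the whole interval.

Thus $I$ is the union of one or two compact intervals $X$ on which $f^2:X\to X$ is exact. We call them *bases*. In particular, $f$ is not constant on any nondegenerate interval.

### 4.1. Estimates for a single iterate

**Lemma 7.** *The bounds on $\theta(f)$ in Theorem 2 hold.*

*Proof.* For fixed $\theta$, it suffices to verify (1) for subintervals of a neighbourhood of each point. Indeed, compactness then handles all short intervals, while intervals of length bounded below have images of length bounded below. Also, (1) for one value of $\theta$ implies it for all larger values. Near a non-critical point it holds with $\theta=0$. Write $a=|fJ|/|J|$.

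Suppose $f$ is $C^r$ on the neighbourhood. We may assume $a<1$. Given $x\in J$, choose an interval $J'\subset J$ containing $x$, of length $s=a^{1/r}|J|$. Let $Q$ be the Taylor polynomial of $f$ at $x$ of degree $\lceil r\rceil-1$. Then $|f-Q|\le Ms^r$ on $J'$, with $M$ independent of $x$ and $J$. Rescaling, and the equivalence of norms on polynomials of bounded degree, give

$$s|f'(x)|\le C_r\operatorname{osc}_{J'}Q\le C_r(a|J|+2Ms^r).$$

Hence $|f'(x)|\le C_r(1+2M)a^{1-1/r}$. This proves the $C^r$ assertion and handles case (i).

In case (ii), let $x$ be the endpoint of $J$ farthest from $c$. The quarter of $J$ adjacent to $x$ lies on one side of $c$, at distance at least $|x-c|/2$ from it. Therefore $a\ge\mathrm{const}\,|x-c|^\alpha\ge\mathrm{const}\,\sup_J|f'|$.

In case (iii), put $H=\max_J|f-f(c)|$. If $\min_J|f-f(c)|\le H/2$, then $a\ge|fJ|\ge H/2$. Otherwise $|f'|\ge H/(2C)$ on $J$, so $a\ge H/(2C)$. Since $\sup_J|f'|\le CH^{1-\theta}$, inequality (1) follows. ∎

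### 4.2. Minimal covering intervals

For even $n$, an *$n$-interval* is a compact interval $W$ in a base $X$ such that $f^nW=X$, while no compact subinterval of the interior of $W$ is mapped onto $X$ by $f^n$. Interiors are taken in $\mathbb R$. The map $f^n$ need not be monotone on $W$.

**Lemma 8.** (a) *Each base is covered by two finite families of $n$-intervals, the members of each family being pairwise disjoint.*

(b) *For every $\delta>0$ there is $N(\delta)$ such that every $n$-interval $W$ satisfies $|f^jW|\le\delta$ for $0\le j\le n-N(\delta)$.*

*Proof.* (a) Starting at the left end of $X$, repeatedly cut off the shortest interval mapped onto $X$ by $f^n$, for as long as possible. Each has length at least $L^{-n}|X|$, so the process stops. Add the shortest interval that ends at the right endpoint of $X$ and is mapped onto $X$. This gives a finite cover by $n$-intervals.

Order a minimal subcover from left to right. Members whose indices differ by at least two are disjoint, since otherwise an intermediate member would be redundant. Split the subcover according to parity.

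(b) By exactness and compactness, there is $N$ such that $f^lJ=X$ whenever $J\subset X$ is an interval with $|J|\ge\delta/L$ and $l\ge N$ is even.

Suppose $j\le n-N$ is even and $|f^jW|>\delta/L$. Then a compact subinterval $W'$ of the interior of $W$ has $|f^jW'|\ge\delta/L$. This gives $f^nW'=X$, a contradiction. For odd $j$, apply the Lipschitz bound to $f^{j-1}W$. ∎

It follows from (b) that, for every continuous $\varphi$,

$$\operatorname{osc}_WS_n\varphi=o(n)\quad\text{uniformly over }n\text{-intervals }W.\tag{9}$$

The next lemma is the main estimate. An interval that eventually covers a base can be strongly contracted only rarely. Moreover, its total contraction is bounded by its total expansion.

**Lemma 9.** *Let $\kappa=\theta(f)\Lambda$. Uniformly over $n$-intervals $W$,*

$$|W|\sup_W|(f^n)'|\le e^{\kappa n+o(n)}.$$

*Proof.* Let (1) hold with constants $\theta$ and $C\ge1$. Fix $\varepsilon>0$. Choose $A\ge1$ such that $\sup|(f^l)'|\le Ae^{(\Lambda+\varepsilon)l}$ for all $l$.

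Let $\eta\in(0,1)$. Choose $\delta>0$ such that $f'$ oscillates by at most $(1-e^{-\varepsilon})\eta$ on intervals of length at most $\delta$. For $0\le j<n$, put

$$W_j=f^jW,\qquad a_j=\frac{|fW_j|}{|W_j|},\qquad b_j=\sup_{W_j}|f'|.$$

Then $0<a_j\le b_j\le L$, and

$$1\le\prod_{j<n}a_j=\frac{|X|}{|W|}\le\frac1{|W|}.\tag{10}$$

Let $E$ be the set of $j<n$ with $b_j\le\eta$ or $|W_j|>\delta$, and let $s=\#E$. If $b_j\le\eta$ for exactly $s'$ indices, then (10) gives $1\le\eta^{s'}L^n$. Together with Lemma 8(b), this yields

$$s\le N(\delta)+\frac{n\log L}{\log(1/\eta)}.\tag{11}$$

For $j\notin E$ we have $|f'|\ge e^{-\varepsilon}b_j$ throughout $W_j$, so $b_j\le e^\varepsilon a_j$. For $j\in E$, inequality (1) gives $b_j\le Ca_j^{1-\theta}$. Using both inequalities in (10), we get

$$|W|\prod_{j<n}b_j\le e^{\varepsilon n}C^s\Big(\prod_{j\in E}a_j\Big)^{-\theta}\le e^{\varepsilon n}C^s\Big(\prod_{j\notin E}a_j\Big)^{\theta}.$$

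The indices outside $E$ form at most $s+1$ runs of consecutive integers. Over a run of length $l$, the product of the $a_j$ telescopes and is at most $\sup|(f^l)'|$. Therefore

$$|W|\sup_W|(f^n)'|\le e^{\varepsilon n}C^sA^{s+1}e^{\theta(\Lambda+\varepsilon)n}.$$

Neither $C$ nor $A$ depends on $\eta$. Insert (11) and take the exponential growth rate as $n\to\infty$. Then let $\eta\to0$, $\varepsilon\to0$ and $\theta\to\theta(f)$, in that order. ∎

### 4.3. The lower bound

Let $\psi:I\to\mathbb R^d$ be continuous, and let $u=\log(|f'|+\eta)$ with $\eta>0$. Let $\nu$ be ergodic and let $X$ be a base, so that $\nu(X)\ge1/2$. We claim that $(\nu(\psi),h(\nu)-\nu(u))$ is realizable on $X$.

Write $B_l(x,\delta)=\{y:|f^jx-f^jy|\le\delta\text{ for }0\le j<l\}$. The Brin–Katok theorem [BK] states that, for $\nu$-almost every $x$,

$$\lim_{\delta\to0}\liminf_l-\tfrac1l\log\nu(B_l(x,\delta))=h(\nu).$$

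Fix $\varepsilon>0$ and take $\delta$ small enough. By this theorem and Birkhoff's, for all large even $n$ there is $A_n\subset X$ with $\nu(A_n)\ge1/4$ on which

$$\nu\big(B_{n-N(\delta)}(x,\delta)\big)\le e^{-n(h(\nu)-\varepsilon)},\quad|S_n\psi-n\nu(\psi)|\le\varepsilon n,\quad S_nu\le n(\nu(u)+\varepsilon).$$

One of the two families in Lemma 8(a) covers a part of $A_n$ of measure at least $1/8$. Let $G$ be the union of its members that meet $A_n$. By Lemma 8(b), each such member lies in one of the Bowen balls above. So there are at least $\frac18e^{n(h(\nu)-\varepsilon)}$ of them.

By (9), for large $n$ we have on $G$

$$|S_n\psi-n\nu(\psi)|\le2\varepsilon n,\qquad|(f^n)'|\le e^{n(\nu(u)+2\varepsilon)}.$$

For each member $W$ and each Borel set $E\subset X$, the map $f^n$ sends $W\cap f^{-n}E$ onto $E$. Consequently

$$m(G\cap f^{-n}E)\ge\tfrac18e^{n(h(\nu)-\nu(u)-3\varepsilon)}m(E),$$

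which proves the claim.

Now let $\mu$ be any invariant probability. The ergodic decomposition and Lemma 5 give

$$\liminf_n\tfrac1n\log m\big(|S_n\psi/n-\mu(\psi)|<\varepsilon\big)\ge h(\mu)-\mu(u).$$

As $\eta\downarrow0$, the right side increases to $F(\mu)$. The left side is at most $0$, so

$$\int\log|f'|\,d\mu\ge h(\mu)\ge0.\tag{12}$$

In particular $\log|f'|\in L^1(\mu)$ and $F\le0$. The sets $\{\nu:|\nu(\psi)-\mu(\psi)|<\varepsilon\}$ form a neighbourhood basis at $\mu$. Since $F$ and $\operatorname{reg}F$ have the same supremum on every open set, (L) follows.

### 4.4. The upper bound

Let $\varphi$ be continuous, let $\varepsilon>0$, and let $n$ be large and even. By Lemma 8(a) and (9), there is a finite family $\mathcal W$ of disjoint $n$-intervals in a single base such that

$$\sum_{W\in\mathcal W}|W|e^{\inf_WS_n\varphi}\ge e^{-\varepsilon n}\int_Ie^{S_n\varphi}dm.$$

The lengths of $n$-intervals tend to zero uniformly. So each family constructed in Lemma 8(a) has at least two members when $n$ is large.

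The image under $f^n$ of each member of $\mathcal W$ contains all the members. Let $\Omega$ be the compact set of points whose $f^n$-orbits stay in $\bigcup\mathcal W$. The itinerary map $\Omega\to\mathcal W^{\mathbb N}$ is then a continuous surjective factor map. Hence every Bernoulli measure lifts to an ergodic $f^n$-invariant measure on $\Omega$.

Apply Lemma 6 with

$$u=\varphi-\log|f'|,\qquad w_W=|W|\exp\big(\inf_WS_n\varphi-n(\kappa+\varepsilon)\big).$$

Its hypotheses hold by Lemma 9 and (12). We obtain an ergodic $f$-invariant measure $\mu_n$ of positive entropy with

$$\tfrac1n\log\int_Ie^{S_n\varphi}dm\le F(\mu_n)+\mu_n(\varphi)+\kappa+2\varepsilon.$$

Passing from $n$ to $n+1$ changes the integral by a bounded factor. Thus

$$\limsup_n\tfrac1n\log\int_Ie^{S_n\varphi}dm\le\sup_\mu\big(F(\mu)+\mu(\varphi)\big)+\kappa.$$

The function $F$ is concave, so Lemma 4 gives (U$_\kappa$).

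Finally, let $F_+$ equal $F$ on invariant measures with almost everywhere positive Lyapunov exponent, and $-\infty$ elsewhere. This function is also concave. By (12), each $\mu_n$ has positive exponent, so (U$_\kappa$) also holds with $\operatorname{reg}F_+$. If $\kappa=0$, comparison with (L) on small neighbourhoods gives $\operatorname{reg}F\le\operatorname{reg}F_+$. The reverse inequality is trivial. This proves Theorem 2. ∎

## 5. Proof of Theorem 3

We round the tip of the tent map $T_0(x)=1-2|x|$ on $[-1,1]$. At one sequence of times, a subexponentially large set of points will have followed the critical orbit near $p=1/3$. At another sequence of times, staying near $p$ will have an exponential cost.

### 5.1. The shape of the tip

Put $\gamma=\rho-1\ge2$ and $t_k=4^{-k}$ for $k\ge1$. For parameters $0<\sigma_k\le4^{-k^2}$, to be chosen below, define on $\mathbb R$

$$d_k(t)=\sqrt{(t-t_k)^2+\sigma_k^2},\qquad v_k(t)=\frac1{d_k(t)+t-t_k}=\frac{d_k(t)-(t-t_k)}{\sigma_k^2}.$$

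Each $v_k$ is positive, decreasing and convex. We have $v_k'=-v_k/d_k$ and, by scaling, $|(1/d_k)^{(i)}|\le C_id_k^{-1-i}$. Induction gives

$$|v_k^{(i)}|\le C_iv_kd_k^{-i},\tag{13}$$

with constants independent of $k$. For $t\ge2t_k$ we have $d_k\ge t/2$ and $v_k\le1/t$. Hence $V=\sum_kt_kv_k$ is smooth, positive, decreasing and convex on $(0,\infty)$.

Fix a smooth function $\chi$ on $[0,\infty)$ with $\chi=0$ on $[1,\infty)$, $\chi''>0$ on $[0,1)$ and $\chi(1/2)=1$. Define

$$U=1+\chi V,\qquad g(t)=\int_0^tU^{-\gamma}.$$

The function $U$ is convex and nonincreasing. The function $g$ is strictly increasing and convex, with $g'\le1$. Also $g'=1$ on $[1,\infty)$ and $g(1)<1$.

**Smoothness.** On $(0,1/2]$ we have $V\le U$, and $1/d_k\le4U/t$ for every $k$. The second inequality is clear if $t\ge2t_k$. Otherwise it follows from $1/d_k\le2v_k\le2V/t_k$.

By (13), $|U^{(i)}|\le C_iU(U/t)^i$ on $(0,1/2]$. The chain rule then gives

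$$|g^{(j+1)}(t)|\le C_jU^{j-\gamma}t^{-j}.$$

On $[t_{k+1},t_k]$ we have $U\ge t_k/\sigma_k\ge4^{k^2-k}$, so $U$ grows faster than every power of $1/t$. It follows that $g(|t|)$ is $C^r$ for every integer $r<\rho$, and that $g(t)=O(t^N)$ for every $N$.

**Behaviour near $t_k$.** There is $B_k\ge1$, depending on the parameters only through $\sigma_1,\dots,\sigma_{k-1}$, such that

$$g'\ge B_k^{-1}g^{1-1/\rho}\ \text{ on }[t_k,2t_k],\qquad g(2t_k)\ge B_k^{-1},\qquad g(t_k)\le B_k\sigma_k^\rho.\tag{14}$$

To prove this, write $t=t_k+s$ with $0\le s\le t_k$. Then

$$s+\sigma_k\le1/v_k(t)\le2s+\sigma_k\le1.$$

The terms of $V(t)$ with index $j<k$ are at most $t_jv_j(0)$. Those with $j>k$ have sum at most $1$. So $U(t)\le A_kv_k(t)$, where $A_k$ depends only on the earlier parameters. Therefore

$$g'(t)\ge A_k^{-\gamma}(s+\sigma_k)^\gamma.$$

On the other hand, $U\ge t_kv_k$ on $(0,2t_k]$. Since $\gamma>1$, scaling gives $\int_{-\infty}^{t_k}v_k^{-\gamma}=C\sigma_k^\rho$ with $C<\infty$. Thus

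$$g(t)\le t_k^{-\gamma}\int_{-\infty}^tv_k^{-\gamma}\le C't_k^{-\gamma}(s+\sigma_k)^\rho.$$

These two estimates imply (14).

**Choice of parameters.** Start with $N_0=1$. At step $k$, choose an integer

$$M_k\ge\max(2kN_{k-1},\ k\log_2B_k)$$

and put $N_k=(k+1)M_k$. Then choose $\sigma_k\le4^{-k^2}$ with $B_k\sigma_k^\rho\le2^{-3N_k}$. By (14),

$$g(t_k)\le2^{-3N_k},\qquad g(2t_k)\ge2^{-M_k}.\tag{15}$$

### 5.2. The map

The tent map realizes every itinerary. Choose $z$ such that $T_0^jz\in[-1,0]$ when $j\ge0$ is even and outside $\bigcup_k[M_k,N_k]$, and $T_0^jz\in[0,1]$ for all other $j$.

No two consecutive iterates of $z$ are negative. If $|y|<1/8$, then both $T_0^2y$ and $T_0^3y$ are negative. Hence $|T_0^jz|\ge1/8$ for all $j$. Also $-1/2\le z\le-1/8$.

Choose an integer $i$ so large that the number $\delta$ defined by $4\delta(1-g(1))=2^{-i}(1+z)$ satisfies $\delta\le2^{-8}$. Define

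$$f(x)=1-2\delta\big(1-g(1)+g(|x|/\delta)\big),\qquad x\in[-1,1].$$

Then $f=T_0$ outside $(-\delta,\delta)$, and $|f'|\le2$. The point $p=1/3$ is fixed with multiplier $-2$, so $\Lambda(f)=\log2$. The only critical point is $0$.

Put $c_j=f^j(0)$. Then $c_2=-1+2^{-i}(1+z)$, and the orbit moves monotonically from $c_2$ to $c_{i+2}=z$. Therefore

$$|c_j|\ge1/8\qquad(j\ge1).$$

In particular the critical point is non-recurrent. The interval $I=[c_2,c_1]$ is invariant, and our example is $f|_I$, up to a smooth change of coordinate made in §5.6. The measure estimates below hold both on $I$ and on $[-1,1]$.

For $0<|x|\le2\delta$, put $\Delta(x)=c_1-f(x)=2\delta g(|x|/\delta)$. Define the integer $\ell=\ell(x)\ge2$ by

$$\tfrac1{32}\le2^{\ell-1}\Delta(x)<\tfrac1{16}.$$

By induction on $j=1,\dots,\ell$, the interval between $f^jx$ and $c_j$ has length $2^{j-1}\Delta(x)$ and avoids $[-1/16,1/16]$. So $f^{\ell-1}$ is affine on $[f(x),c_1]$, with slope $\pm2^{\ell-1}$.

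If $t=|x|/\delta\le1$, then $g(t)\asymp2^{-\ell}$, with constants depending only on $\delta$. Convexity of $g$ also gives

$$|(f^\ell)'(x)|\ge\frac{g'(t)}{32\delta\,g(t)}\ge\frac{g'(t)}{g(t)}\ge1.\tag{16}$$

### 5.3. Exactness

First suppose that a nondegenerate interval $J\subset I$ contains $p$. Since $f^2[p-s,p]=[p-4s,p]$ whenever $p-s\ge\delta$, some iterate of $J$ contains $[\delta,p]$. Now

$$f^2[\delta,p]\supset[-1/2,0],\qquad f^2[-1/2,0]=I.$$

It remains to exclude a nondegenerate compact interval $J$ whose iterates all avoid $p$. Choose $e\in[\delta,2\delta)$ of the form $2^{-j}/3$. Both $e$ and $-e$ are eventually mapped to $p$. Thus each iterate $K$ of $J$ either avoids $(-\delta,\delta)$ or lies in $(-2\delta,2\delta)$.

In the first case $|fK|=2|K|$. In the second case we may assume, by symmetry, that $K$ contains $[x',x]$ with $0\le x'<x$ and $x-x'\ge|K|/2$. Convexity gives $\Delta(x')\le\Delta(x)x'/x$. Hence, with $\ell=\ell(x)$,

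$$|f^{\ell}K|\ge2^{\ell-1}\Delta(x)\frac{x-x'}x\ge\frac{x-x'}{64\delta}\ge2|K|.$$

The iterates of $J$ would therefore have unbounded lengths, which is impossible. So $f|_I$ is exact.

### 5.4. The times $N_k$

For $M_k\le j\le N_k$ we have $|T_0^jz-p|\le2^{j-N_k}$. Since $M_k/N_k\to0$, it follows that $\delta_0^{N_k}\to\delta_p$.

If $|x|\le\delta t_k$, then (15) gives $c_1-f(x)\le2^{-3N_k}$. For large $k$ this implies

$$|f^jx-c_j|\le2^{-2N_k}\qquad(1\le j\le N_k).$$

Thus $\delta_x^{N_k}\to\delta_p$ uniformly over these $x$. They have measure $2\delta4^{-k}=e^{-o(N_k)}$. This proves the first assertion of (2).

### 5.5. The times $M_{k+1}$

Put $\beta(l)=1+\#\{1\le j<l:c_j<0\}$. This function is nondecreasing. By the choice of $z$,

$$\beta(l)\ge\tfrac12(l-N_k)-O(1)\qquad(1\le l\le M_{k+1}),\tag{17}$$

with a constant independent of $k$.

**Claim.** *For each $\eta\in(0,1/\rho)$ there is $\Gamma$ such that, for $0<|x|<\delta$ and $\ell=\ell(x)$,*

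$$\log_2|(f^\ell)'(x)|\ge(1/\rho-\eta)\ell-\Gamma\beta(\ell).\tag{18}$$

*Proof.* Put $t=|x|/\delta$. Suppose first that $2M_k\le\ell\le2N_k$ with $k$ large. Since $g(t)\asymp2^{-\ell}$, (15) gives $t\in[t_k,2t_k]$. By (14) and (16),

$$\log_2|(f^\ell)'(x)|\ge\frac\ell\rho-\log_2B_k-O(1)\ge\frac\ell\rho-\frac\ell{2k}-O(1).$$

This implies (18) for large $k$.

Suppose next that $2N_k\le\ell\le2M_{k+1}$ with $k$ large. The number $l=\min(\ell,M_{k+1})$ is at least $2N_k$ and at least $\ell/2$. By (17), $\beta(\ell)\ge l/4-O(1)\ge\ell/9$. The left side of (18) is nonnegative by (16), so $\Gamma\ge9$ suffices.

Only finitely many values of $\ell$ remain. Since $\beta\ge1$, they are handled by increasing $\Gamma$. ∎

Fix $\varepsilon\in(0,1/3)$. The set $G_\varepsilon=\{\mu:\mu([-1,\delta])<\varepsilon\}$ is an open neighbourhood of $\delta_p$. Let $n=M_{k+1}$ and suppose $\delta_x^n\in G_\varepsilon$. We discard the countably many preimages of $0$.

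Split the orbit of $x$ into consecutive blocks. A block starting at a point $y$ has length $1$ if $|y|\ge\delta$. Otherwise it is a *critical block*, of length $\ell(y)$. The first $l$ points of a critical block include at least $\beta(l)$ points of $[-1,\delta]$.

Let $\tau$ be the last starting time of a block with $\tau\le n$. If $\tau<n$, this block is critical and $\beta(n-\tau)\le\varepsilon n$. By (17) and $N_k=o(M_{k+1})$, we get

$$\tau\ge(1-3\varepsilon)n$$

for large $k$. Non-critical blocks have derivative of modulus $2$. Applying (18) to the completed critical blocks gives

$$\log_2|(f^\tau)'(x)|\ge an,\qquad a:=(1/\rho-\eta)(1-3\varepsilon)-\Gamma\varepsilon.$$

Group the points $x$ according to $\tau$ and the set $\{j<\tau:f^jx<0\}$. This set has fewer than $\varepsilon n$ elements. So there are at most $(n+1)2^{nH(\varepsilon)}$ groups, where $H$ is the binary entropy function.

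On each group $f^\tau$ is injective, because $f$ is injective on each side of $0$. By change of variables, each group has measure at most $2\cdot2^{-an}$. Hence

$$\liminf_n\tfrac1n\log m(\delta_x^n\in G_\varepsilon)\le\big(H(\varepsilon)-a\big)\log2.$$

Let $\varepsilon\to0$ and then $\eta\to0$. This proves the second assertion of (2).

### 5.6. The Schwarzian derivative

Write $\mathcal S$ for the Schwarzian derivative and put $u=(g')^{-1/2}=U^{\gamma/2}$. Since $\gamma\ge2$ and $U''\ge\chi''V$,

$$\mathcal Sg=-\frac{2u''}u\le-\frac{2U''}U\le-\frac{2\chi''}{\chi+1/V}\le0.$$

Thus $\mathcal Sf\le0$ away from $0$. The set where $|f'|\le1$ has the form $\{|x|\le\delta t_*\}$ with $t_*<1$. On that set, away from $0$, the same formula gives $\mathcal Sf\le-b$ for some $b>0$.

Choose $\lambda>0$ with $\lambda^2/2<b$. Put $\Phi(x)=e^{\lambda x}$ and $\tilde f=\Phi\circ f\circ\Phi^{-1}$. Since $\mathcal S\Phi=-\lambda^2/2$, the chain rule gives

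$$(\mathcal S\tilde f\circ\Phi)\,(\Phi')^2=\mathcal Sf+\tfrac{\lambda^2}2\big(1-(f')^2\big)<0\qquad(x\ne0).$$

All the other properties in Theorem 3 are preserved by this smooth conjugacy. The proof is complete. ∎

## References

[B] J. Buzzi, *Intrinsic ergodicity of smooth interval maps*, Israel J. Math. 100 (1997), 125–161.

[BK] M. Brin and A. Katok, *On local entropy*, in Geometric Dynamics, Lecture Notes in Math. 1007, Springer, 1983, 30–38.

[C] Y. M. Chung, *Recurrence times and large deviations*, arXiv:0801.2409. See also *Large deviations on Markov towers*, Nonlinearity 24 (2011), 1229–1252.

[CRT] Y. M. Chung, J. Rivera-Letelier and H. Takahasi, *Large deviation principle in one-dimensional dynamics*, Invent. Math. 218 (2019), 853–888.

[CT1] Y. M. Chung and H. Takahasi, *Large deviation principle for Benedicks–Carleson quadratic maps*, Comm. Math. Phys. 315 (2012), 803–826.

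[CT2] Y. M. Chung and H. Takahasi, *Large deviation principle for S-unimodal maps with flat critical point*, arXiv:1708.03695.

[D] A. Delplanque, *Hyperbolic absolutely continuous invariant measures for $C^r$ one-dimensional maps*, arXiv:2410.23021.

[DZ] A. Dembo and O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed., Springer, 1998.

[K] Y. Kifer, *Large deviations in dynamical systems and stochastic processes*, Trans. Amer. Math. Soc. 321 (1990), 505–524.

[R] S. Ruette, *Chaos on the Interval*, University Lecture Series 67, Amer. Math. Soc., 2017.

[TT] H. Takahasi and M. Tsujii, *Existence of large deviations rate function for any S-unimodal map*, arXiv:1908.07716.

[Y] Y. Yomdin, *Volume growth and entropy*, Israel J. Math. 57 (1987), 285–300.
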